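\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{{\bf Even four-dimensional Galois representations and the groups $\Sp(4,p)$ as Galois groups over $\Q$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\Sp(4,p)$ is a Galois group over $\Q$ for every prime $p$. For $p\equiv\pm1\pmod{16}$ we use a four-dimensional piece of the cohomology of one elliptic surface, which is symplectic with trivial multiplier, and we show that its image is maximal for all these primes. For the other odd primes we obtain regular realizations over $\Q(t)$.
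\end{abstract}

\section{Introduction}

This article solves the inverse Galois problem for the symplectic groups of degree four over prime fields: {\it for every prime $p$ there is a Galois extension of $\Q$ with group $\Sp(4,p)$} (corollary \ref{main}).

The difficulty is one of parity. The representations attached to abelian surfaces and to holomorphic Siegel modular forms have odd multiplier, so no twist of them has values in $\Sp(4)$. We start instead from a family of $\Q$-curves and a dihedral extension of $\Q(t)$. Each gives only a projective representation, but the two obstructions cancel. The cohomology of the tensor product has rank four and trivial multiplier. We compute its restrictions to the decomposition groups at the bad primes $3$ and $5$, and use them to exclude every maximal subgroup of $\Sp(4,p)$ when $p\equiv\pm1\pmod{16}$. The last section treats the remaining primes by twisting a three-parameter family. We do not obtain regular realizations for $p\equiv\pm1\pmod{16}$.

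The simple quotient ${\rm PSp}(4,p)$ was realized for all $p\geq5$ by Zywina [Z2], after partial results of H\"afner and Reiter recalled there. The groups ${\rm GSp}(4,p)$ come from abelian surfaces (see [A-V]), and automorphic methods give projective symplectic groups over larger fields ([K-L-S], [A-D-S-W]). None of these results gives the non-split double cover $\Sp(4,p)$, and we know of no published realization of it for infinitely many $p$. For comparison, the primes $p\geq5$ for which $\SL(2,p)$ has been realized are $5,7,11,13,19$ (see [Ka]), whereas ${\rm PSL}(2,p)$ is known for all of them [Z1].

The idea of using one isolated elliptic surface for infinitely many primes is Zywina's [Z1], and our representations are of the kind attached by Scholl [Sc] to cusp forms of weight three. The determination of images through tame inertia and a list of maximal subgroups goes back to Serre [Se]. In sections 4.1, 5.1 and 5.2.2 we use the four-dimensional form of this method given by Dieulefait and Vila [D-V]. Section 6 combines the middle convolution ([K], [D-R], [D-W]) with Shih's twist by $\Q(\sqrt{\pm p})$ [Sh] and with the conic obstruction familiar from Mestre's work on curves of genus two [Me].

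We write $\chi$ for the $p$-adic cyclotomic character and for its reduction. The symbol $(a,b)$ denotes a quaternion class, and Brauer groups are written additively. Frobenius elements are arithmetic.

\section{The geometric representations}

In sections 2 to 5 we assume $p\equiv\pm1\pmod{16}$, so $p\geq17$, and we fix $\sqrt2\in\Z_p$. Put $k=\Q(t)$ and
$$A=5t^2-12t+12,\quad B=5t^2+18t+45,\quad C=t^2+3t+6,\quad D=5t+18.$$
These polynomials satisfy
\begin{equation}\label{id}
t^4B+432=C^2A,\qquad 8B=3A+D^2,\qquad 3A=(3t-6)^2+6t^2.
\end{equation}
The divisor formed by $\infty$ and the zeros of $tABC$ is \'etale over $\Z[1/30]$. Let $\mathcal U$ be its complement in $\PP^1_{\Z[1/30]}$.

\subsection{A family of $\Q$-curves}

Define
$$J=-\frac{t^4B}{432},\qquad s^2=1-\frac1J=\frac{C^2A}{t^4B},\qquad \lambda=\frac{1+s}2,$$
and let $E$ be the elliptic curve $y^2=x(x^2+2x+\lambda)$ over $k(s)=k(\sqrt{AB})$. Let $\sigma$ send $s$ to $-s$ and fix $\sqrt{-2}$. The quotient of $E^\sigma$ by $(0,0)$ is the twist of $E$ by $-2$, so there is a $2$-isogeny $\mu:E^\sigma\to E$ over $k(s,\sqrt{-2})$. We have $\mu\mu^\sigma=\pm2$. The sign is negative, because $\mu$ becomes an endomorphism at $\lambda=1/2$.

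For $g\in G_k$ define $\kappa(g)\in\{0,1\}$ by $g(s)=(-1)^{\kappa(g)}s$, and consider the automorphism
$$r(g)=(\mu/\sqrt2)^{\kappa(g)}\circ g$$
of the Tate module $T_pE$. Its determinant is $\chi(g)$. If $\nu$ is the character of $\Q(\sqrt{-2})$, then
$$r(g)r(h)=\nu(g)^{\kappa(h)}(-1)^{\kappa(g)\kappa(h)}\,r(gh).$$
Thus $r$ is a representation up to sign, with obstruction (cf. [Q])
\begin{equation}\label{ob1}
(-2,AB)+(AB,AB)=(2,AB).
\end{equation}

This construction is pulled back from the $J$-line. On that line the local monodromy is as follows, up to sign, in any characteristic other than $2$ and $p$. At $J=\infty$ it is unipotent. At $J=1$ it is $\mu/\sqrt2$, with eigenvalues $\pm i$. At $J=0$ it has eigenvalues $\zeta_8^{\pm1}$, since its square is the monodromy of order four of $E$ at $\lambda=\infty$. By (\ref{id}), on the $t$-line these three types occur at $\infty$, at the roots of $A$ and at the roots of $B$ respectively. At all other points the monodromy is $\pm1$.

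\subsection{A dihedral extension}

Put $b=8B$, and let $\xi_1,\xi_2$ satisfy
$$\xi_1^2=6(b+D\sqrt b),\qquad \xi_2^2=6(b-D\sqrt b).$$
Then $(\xi_1\xi_2)^2=36\cdot3Ab$. The group $G_k$ acts on $\xi_1,\xi_2$ by signed permutations, and this gives a homomorphism $\bar\rho$ to the dihedral group of order $8$, unramified on $\mathcal U$. Its determinant is the character of $\sqrt{3A}$. Inertia is generated by a reflection at the roots of $A$ and by a rotation of order four at the roots of $B$. It is trivial at all other points, including $\infty$.

Embed the dihedral group in ${\rm SO}(3)$ by $g\mapsto(g,\det g)$. Its inverse image in ${\rm SU}(2)$ is the quaternion group $Q_{16}$. This group has traces in $\Z[\sqrt2]$, so we may regard it as a subgroup of $\SL(2,\Z_p)$. Let $\rho:G_k\to Q_{16}$ be a lift of $\bar\rho$ as a map of sets. Then ${\rm tr}\,\rho(g)$ equals $\pm2$, $0$ or $\pm\sqrt2$ when $\bar\rho(g)$ has order $1$, $2$ or $4$.

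The twist of the sum of three squares by $\bar\rho$ is $\langle3A,12b,36Ab\rangle$, and its even Clifford algebra is $(-3A,-3b)$. The spinor norm of $\bar\rho(g)$ is $2$ if $g$ moves $\sqrt b$, and $1$ otherwise. By Fr\"ohlich's formula [Fr], the obstruction attached to $\rho$ is the difference of the two Clifford invariants plus the spinor class:
\begin{equation}\label{ob2}
(-3A,-3b)+(-1,-1)+(2,b).
\end{equation}

\begin{lema}
The classes {\rm(\ref{ob1})} and {\rm(\ref{ob2})} are equal.
\end{lema}
\pf By (\ref{id}), $(-3A,b)=0$ and $(3A,-6)=0$. Moreover $(2,b)=(2,B)$. Hence the sum of the two classes is
$$(2,A)+(-3A,-3)+(-1,-1)=(A,-6)+(3,-1)=(3,-6)+(3,-1)=(3,-2),$$
which vanishes because $3-2=1$.\qed

\subsection{The tensor product and its cohomology}

Since ${\rm Pic}\,\mathcal U=0$, the group $H^2(\pi_1(\mathcal U),\pm1)$ injects into ${\rm Br}(k)$. By the lemma we can therefore choose the signs of $\rho$ so that
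$$L=r\otimes\rho$$
is a lisse $\Z_p$-sheaf of rank four on $\mathcal U[1/p]$. It carries a perfect symmetric pairing with values in $\Z_p(1)$. After twisting by quadratic characters built from $t$, $B$ and $C$, we may assume that $L$ is unramified at the zeros of $tC$, and that its local monodromy has eigenvalues
$$(1,1,-1,-1)\ \mbox{ at the roots of }A,\qquad(1,1,i,-i)\ \mbox{ at the roots of }B.$$

\begin{lema}\label{cusp}
The local monodromy of $L$ at $\infty$ is minus a unipotent element.
\end{lema}
\pf The polynomials $A,B,C$ are positive on $\mathbb R$. Hence the curve with function field $k(s)$ has a real oval on which $s>0$, and this oval maps bijectively to $\PP^1(\mathbb R)$. The quadratic twist $E^{(t)}$ has good reduction at every finite point of the oval, including $t=0$. At $\infty$ its monodromy is minus a unipotent element, since $E$ has multiplicative reduction there.

Over $k(s)$ we have $L=T_pE^{(t)}\otimes\rho'$, where $\rho'$ is a true representation lifting $\bar\rho$. It is unramified at the finite points of the oval. The $\xi_j$ are real for real $t$, so complex conjugation acts on $\rho'$ by a scalar, which is constant along $\mathbb R$. Inertia at $\infty$ is generated by the product of the conjugations on its two sides. Therefore $\rho'$ is unramified at $\infty$.\qed

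Define
$$V=H^1(\PP^1_{\bar\Q},j_*L),\qquad\bar V=V/pV.$$
The finite local monodromies have order prime to $p$, and the monodromy at $\infty$ has no fixed vector modulo $p$. So $j_*$ commutes with reduction, and $H^0$ and $H^2$ vanish modulo $p$. By the Euler characteristic formula, $V$ is free of rank $2\cdot2+2\cdot2+4-8=4$. Poincar\'e duality gives a perfect alternating pairing $V\times V\to\Z_p$, invariant under $G_\Q$. We obtain a representation
$$\sigma_p:G_\Q\longrightarrow\Sp(4,\Z_p).$$
It is unramified outside $30p$, because $L$ is tame along a divisor which is \'etale over $\Z[1/30]$.

\section{Classification of subgroups of $\Sp(4,p)$}

The maximal subgroups of $\Sp(4,p)$ were found by Mitchell [Mi]; see also [B-H-R], tables 8.12 and 8.13. We use the list in the following form.

\begin{prop}\label{class}
Let $p\geq11$, and let $G$ be a proper subgroup of $\Sp(4,p)$, acting on $\bar\F_p^{\,4}$. Then one of the following holds:\\
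1) $G$ stabilizes a line;\\
2) $G$ stabilizes a Lagrangian plane;\\
3) $G$ permutes two mutually orthogonal non-degenerate planes;\\
4) $G$ permutes transitively two complementary Lagrangian planes;\\
5) $G$ lies in the image of the symmetric cube of $\SL(2)$;\\
6) the order of $G$ has no prime factor larger than $5$.
\end{prop}

\section{The action of inertia and of Frobenius elements}

\subsection{The prime $p$}

Let $Y$ be the smooth projective curve with function field $k(s,\xi_1,\xi_2)$. On $Y$ the sheaf $L$ is the sum of two copies of $T_pE^*$, for a quadratic twist $E^*$ of $E$, and it is lisse away from $t=\infty$. The map $J:Y\to\PP^1$ has ramification index exactly $4$ above $0$ and exactly $2$ above $1$, and it is unramified above all other finite values. Hence the period map of $E^*$ is unramified. In other words, each geometric component of the associated surface $\mathcal E\to Y$ is an elliptic modular surface. By the Shimura isomorphism, the parabolic part of $H^2(\mathcal E)$ has only the Hodge types $(2,0)$ and $(0,2)$ (see [Shi]).

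The curve $Y$ and the double cover which defines $E^*$ come from covers of $\mathcal U$ that are \'etale with a $2$-group as monodromy group. So they have good reduction at $p$. The same holds for $\mathcal E$, whose singular fibres are of type $I_n$ or $I_n^*$ and lie over the \'etale divisor of cusps. Now $V\otimes\Q_p$ is a direct summand of $H^1(Y_{\bar\Q},j_*L)\otimes\Q_p$. It is therefore crystalline, with Hodge--Tate weights in $\{-1,1\}$. Theorem 5.3 of [F-L], applied as in [D-V], gives:

\begin{lema}\label{atp}
Inertia at $p$ acts on the semisimplification of $\bar V\otimes\bar\F_p$ through characters $\omega_n^{\,d_0+d_1p+\dots+d_{n-1}p^{n-1}}$, where $\omega_n$ is a fundamental character of level $n$ and every $d_j$ is $\pm1$.
\end{lema}

\subsection{The prime $2$}

\begin{lema}\label{at2}
Let $g$ belong to the wild inertia group at $2$. The eigenvalues of $\sigma_p(g)$ are $16$-th roots of unity, and the product of any two of them is an $8$-th root of unity.
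\end{lema}
\pf Consider $j_*L$ on $\PP^1_{\Q_2}$. At every closed point, the elements of the Weil group have traces in $\Q(\sqrt2)$ on the stalk. Indeed, the composite of such an element with an isogeny has rational trace on the Tate module of an elliptic curve, and ${\rm tr}\,\rho$ lies in $\Z[\sqrt2]$. At a root of $AB$ one averages over the finite local monodromy, and at $\infty$ the stalk is zero.

By Zheng's theorem [Zh], the property that all local Weil traces lie in a given number field is preserved by the six operations over a local field. Hence the characteristic polynomial of $\sigma_p(g)$ has coefficients in $\Q(\sqrt2)$. The order of $\sigma_p(g)$ is a power of $2$. Over $\Q(\sqrt2)$ the root $\zeta_{32}$ has degree $8$ and $\zeta_{16}$ has degree $4$. So either all four eigenvalues have order $16$, or all are $8$-th roots of unity.\qed

\subsection{Specialization at a bad prime}

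Let $\ell=3$ or $5$. The sheaf $L$ is tame at every divisorial valuation of residue characteristic $\ell$. This is because $E$ has a point of order two, so that $E$ becomes semistable, and $\rho$ trivial, over a tower of quadratic extensions.

Choose a coordinate $z=ct$ with $c\in\bar\Q_\ell^*$. The Gauss valuation of $z$ is stable under $G_{\Q_\ell}$, so this group acts on the $z$-line $Z$ over $\bar\F_\ell$. Let $S\subset Z$ be the set of reductions of the five singular points of $L$. By Abhyankar's lemma and [SGA7], XIII, 2.1.11, the nearby cycles of $L$ form a lisse sheaf $\Psi$ of rank four on $Z\setminus S$. It is given by the restriction of $L$ to the decomposition group of the Gauss valuation. At a point of $S$ to which only one singular point reduces, $\Psi$ and $L$ have the same local monodromy, and taking nearby cycles commutes with $j_*$.

\begin{lema}\label{spec}
Suppose that at the other points of $S$ the local monodromy of $\Psi$ has no fixed vector modulo $p$. Then $H^1(Z,j_*\Psi)$ is a $G_{\Q_\ell}$-stable direct summand of $V$.
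\end{lema}
\pf Take a semistable model which separates the five points and has $Z$ as a component. The other points of $S$ become the nodes on $Z$. Since $L$ is tame, the nearby cycles at such a node are the cohomology of the local monodromy of $\Psi$, so they vanish. The complex of nearby cycles therefore splits as the sum of $j_*\Psi$ and a complex supported on the other components.\qed

\subsection{The prime $5$}

\begin{prop}\label{at5}
The image of inertia at $5$ on $\bar V$ contains an element $1+N$ with $N^2=0$ and $N$ of rank two. Over $\bar\F_p$, the group $G_{\Q_5}$ acts on $\ker N$ through two characters $\alpha,\beta$ with $\alpha\beta=\chi$, and $N$ identifies $\bar V/\ker N$ with $(\ker N)(-1)$. On inertia $\alpha^4=1$. For every Frobenius lift $\phi$, the values $\alpha(\phi)$ and $\beta(\phi)$ are the reductions of two conjugate Gaussian integers of norm $5$.
\end{prop}
\pf Take $z=5t$, and work over the henselization of $\Q_5(z)$ at the Gauss valuation $v$. We have $5A\equiv5B\equiv z(z-2)\pmod5$. Thus $S=\{0,2,\infty\}$, and only one singular point reduces to $\infty$. Also $v(J)=-5$. So $s$ lies in the henselization, and $E$ is a quadratic twist of a Tate curve whose parameter $q$ has valuation $5$ or $10$.

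We have $v(b)=v(A)=-1$ and $v(D)=0$. Hence $b/3A$ and $\xi_j^2/b$ are congruent to $1$, and $\bar\rho$ factors through the quadratic character of $3A$, that is, of $15z(z-2)$. Over $\Z_p[i]$ this gives
$$L=T_q\otimes(\psi\oplus\psi^{-1}),\qquad 0\to\Z_p(1)\to T_q\to\Z_p\to0,$$
where $T_q$ is the Tate module of the Tate curve and $\psi^2$ is that quadratic character.

Since $i\in\Q_5$, we can write $\psi$ as the product of a character of $G_{\Q_5}$ of order dividing $4$ and a quartic character $\psi_0$ of $\F_5(z)$. The character $\psi_0$ is unramified outside $S$. Its local monodromy has order $4$ at $0$ and at $2$, and order $2$ at $\infty$ by lemma \ref{cusp}. So $H^1(Z,j_*\psi_0^{\pm1})$ has rank one, and the geometric Frobenius acts on it by a Jacobi sum times a unit of $\Z[i]$.

Lemma \ref{spec} applies, and a comparison of ranks gives $V=H^1(Z,j_*\Psi)$. Thus over $\Z_p[i]$ there is an exact sequence
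$$0\to H(1)\to V\to H\to0,\qquad H=H^1(Z,j_*\psi)\oplus H^1(Z,j_*\psi^{-1}).$$
Let $\tau:I_5\to\Z_p(1)$ be the tame character. An element $g$ of a subgroup of index dividing $4$ in $I_5$ acts on $\Psi$ by $1+v(q)\tau(g)N_0$, where $N_0$ is induced by the projection $T_q\to\Z_p$ followed by the inclusion $\Z_p\to T_q(-1)$. On cohomology $N_0$ induces the identity of $H$. Since $p\nmid v(q)$, the proposition follows.\qed

\subsection{The prime $3$}

Put $\gamma=(\sqrt2+\sqrt{-7})/3$. Then $\gamma+\gamma^{-1}=2\sqrt2/3$ and $\gamma^4+\gamma^{-4}=-62/81$.

\begin{prop}\label{at3}
As a representation of $G_{\Q_3}$ we have $V=U_1\oplus(U_2\otimes\delta)$, where $\delta$ is the character of $\Q_3(\sqrt3)$. The representations $U_1,U_2$ are unramified, with the same Frobenius eigenvalues: either $\gamma^{\pm1}$ or $-\gamma^{\pm1}$.
\end{prop}
\pf Take $z=t/\sqrt3$. The induced valuation $v$ of $\Q_3(t)$ has uniformizer $t$ and residue field $\F_3(w)$, where $w=t^2/3=z^2$. Up to factors congruent to $1$,
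$$3A=9(1-w),\qquad b=t^2,\qquad D=-t,\qquad J=w^3.$$
The roots of $A$ reduce to $z=\pm1$, and both roots of $B$ reduce to $z=0$. Choosing $\sqrt b$ close to $D$ gives $\xi_1^2=12t^2$, which equals $w$ up to a square. So $\bar\rho$ is unramified at $v$, with residual extension $\F_3(\sqrt w,\sqrt{1-w})$. The curve $E$ has good reduction at $v$, and $k(s,\sqrt{-2})/k$ is unramified there. Hence inertia at $v$ acts on $L$ by a sign. For $e=0$ or $e=1$, the twist of $L$ by $\sqrt{t^e}$ is unramified, and it defines a sheaf $L'$ on the $w$-line over $\F_3$. Then $\Psi$ is the pull-back of $L'$ twisted by $\sqrt{z^e}$.

At each of the points $w=0,1,\infty$, the local monodromy of $\rho$ has eigenvalues $\pm i$. By section 2.1, the eigenvalues for $L'$ are primitive $8$-th roots of unity at $0$, are $(1,1,-1,-1)$ at $1$, and are $\pm i$ at $\infty$. So the pull-back of $L'$ has eigenvalues $-1$ at $z=\infty$, and lemma \ref{cusp} forces $e=0$. At $z=0$ it has eigenvalues $\pm i$, so lemma \ref{spec} applies. Put
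$$U_1=H^1(\PP^1_{\bar\F_3},j_*L'),\qquad U_2=H^1(\PP^1_{\bar\F_3},j_*(L'\otimes\sqrt w)).$$
Each has rank $4+2+4-8=2$, and each has trivial determinant by duality. Inertia acts on $Z$ by $z\mapsto\delta(g)z$, so $V=U_1\oplus(U_2\otimes\delta)$.

It remains to apply the trace formula over $\F_3$. The stalks at $0$ and $\infty$ vanish. At $w=-1$ the element $\bar\rho({\rm Frob})$ has order two, so the trace is $0$. At $w=1$ the twist by $\sqrt w$ is trivial, and we choose the Frobenius lift which fixes $\sqrt{1-w}$. It has trivial image under $\bar\rho$. It moves $s$, because $s^2=-(1-w)^3/w^3$. So it acts on $L'$ by $\pm(\mu\,{\rm Frob}/\sqrt2)\otimes1$. The invariants of the local monodromy form one copy of the Tate module of the curve with $\lambda=1/2$. This curve is ordinary, with endomorphism ring $\Z[\sqrt{-2}]$. The element $\mu\,{\rm Frob}$ has norm $6$, so it equals $\pm2\pm\sqrt{-2}$. The trace on the stalk is therefore $\pm2\sqrt2$, and $U_1$ and $U_2$ have the same trace $\pm2\sqrt2/3$.\qed

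\subsection{The prime $19$}

\begin{lema}\label{at19}
The trace of ${\rm Frob}_{19}$ on $\bar V$ is not zero.
\end{lema}
\pf The polynomial $AB$ has no root in $\F_{19}$. The required trace is $-1/19$ times the sum over $t\in\F_{19}$ of the traces of Frobenius on $L_t$. Such a trace vanishes unless $\bar\rho({\rm Frob}_t)$ has order $1$ or $4$. Now $3A(t)$ is a square exactly for $t=0,2,3,7,8,10,11,12,17,18$. Among these, $b(t)$ is a non-square for the first four, which gives order $4$. For $t=12$ and $t=18$ the element $\xi_1^2$ is a non-square, which gives order $2$. The remaining data are:
$$\begin{array}{c|cccccccc}
t&0&2&3&7&8&10&11&17\\\hline
\mbox{order of }\bar\rho({\rm Frob}_t)&4&4&4&4&1&1&1&1\\
J&0&4&11&1&14&15&15&13\\
|\mbox{trace on }L_t|&0&4&4&12&8&0&0&8
\end{array}$$
In the last four columns the entry is twice the absolute value of the trace of $E$ over $\F_{19}$. In the first four it is $|a|$, where $a$ is the trace of the endomorphism $\mu\,{\rm Frob}$ of degree $38$. If $a'$ is the trace of $E$ over $\F_{361}$, then $a^2-76=\pm2a'$, and $|a'|=30,30,34$ for $t=2,3,7$. For $t=0$ the curve is supersingular, so $19\mid a$ and $a=0$.

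Whatever the signs are, the sum is congruent to $4$ modulo $8$ and has absolute value at most $36$. It is therefore not divisible by $p$.\qed

\section{Determination of the images}

Let $G\subseteq\Sp(4,p)$ be the image of $G_\Q$ on $\bar V$. We exclude each case of proposition \ref{class}. Let $\phi_3$ and $\phi_5$ be Frobenius lifts at $3$ and $5$. Below, $i$ denotes a suitable square root of $-1$ in $\bar\F_p$. By proposition \ref{at5}, the fourth power of $\alpha(\phi_5)$, or of $\beta(\phi_5)$, is of the form $-7+24i$.

\subsection{Reducible representations}

Suppose that $W\subset\bar V\otimes\bar\F_p$ is a stable line or a stable Lagrangian plane. Write
$$\eta=\det W=\varepsilon_2\varepsilon_3\varepsilon_5\,\chi^m,$$
where $\varepsilon_\ell$ is a Dirichlet character of $\ell$-power conductor. Put $d=4$ for a line and $d=2$ for a plane.

By lemma \ref{atp}, $m=\pm1$ for a line. For a plane, the two characters of inertia at $p$ are both of level one or are conjugate of level two, so $m\in\{0,\pm2\}$. In both cases $md=4h$ with $h\in\{0,\pm1\}$.

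Proposition \ref{at3} gives $\varepsilon_3^2=1$. By proposition \ref{at5}, the restriction of $\eta$ to $G_{\Q_5}$ is $\alpha$ or $\beta$ for a line. For a plane it is $\chi$ if $NW=0$, and $\alpha^2\chi^{-1}$ or $\beta^2\chi^{-1}$ otherwise. Hence $\varepsilon_5^d=1$. By lemma \ref{at2}, the element $y=\varepsilon_2(5)^d$ satisfies $y^4=1$. As $3\equiv-5^3\pmod{128}$, we obtain
\begin{equation}\label{eta}
\eta(\phi_5)^d=y\cdot625^h,\qquad\eta(\phi_3)^d=y^3\cdot81^h.
\end{equation}

The following observation will be used twice. The numbers $81\gamma^{\pm4}$ are the roots of $X^2+62X+6561$. At $X=1,-1,\pm i$ this polynomial takes the values $2^5\cdot3^2\cdot23$, $2^2\cdot5^3\cdot13$ and $6560\pm62i$. The last has norm $4n_0$, where
$$n_0=10759361.$$
Since $p\equiv\pm1\pmod{16}$, it follows that
\begin{equation}\label{obs}
h=\pm1\ \mbox{ and }\ y^3\,81^h=\gamma^{\pm4}\quad\Longrightarrow\quad y^2=-1\ \mbox{ and }\ p\mid n_0.
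\end{equation}

\subsubsection{With a stable line}

Here $h=\pm1$ and $\eta(\phi_3)^4=\gamma^{\pm4}$, so (\ref{obs}) gives $y=\pm i$ and $p\mid n_0$. At $5$, equation (\ref{eta}) reads $y\cdot625^h=-7+24i$.

If $h=1$, then $y(-7-24i)=1$, and taking norms shows that $p$ divides $578$ or $674$. If $h=-1$, then $y=-4375+15000i$, and $p$ divides $244110626$ or $244170626$. These four integers are coprime to $n_0$. So case 1) does not occur.

\subsubsection{With a stable Lagrangian plane}

Now (\ref{eta}) and propositions \ref{at5} and \ref{at3} give
$$y\cdot625^h\in\Big\{25,\ \frac{-7+24i}{25}\Big\},\qquad y^3\cdot81^h\in\{1,\gamma^4,\gamma^{-4}\}.$$

Suppose $h=0$. By the first condition, $p$ divides $25^4-1=2^5\cdot3\cdot13\cdot313$ or one of the norms of $-7+24i-25y$, which are $1600$, $900$, $50$ and $2450$. None of the primes involved is congruent to $\pm1$ modulo $16$.

Suppose $h=\pm1$. By the first condition, $p$ divides
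$$5^{24}-1=2^5\cdot3^2\cdot7\cdot13\cdot31\cdot313\cdot601\cdot390001$$
or one of the norms of $25(-7+24i)-y^{\pm1}$, which are
$$390976,\quad390276,\quad389426,\quad391826.$$
By the second condition and (\ref{obs}), $p$ divides $n_0$ or $3^{16}-1=2^6\cdot5\cdot17\cdot41\cdot193$. So $p$ divides $17\cdot193\cdot n_0$. This integer is coprime to the five integers above, and case 2) does not occur.

\subsection{Imprimitive cases}

\subsubsection{Two non-degenerate planes}

In case 3), the element $1+N$ has odd order, so it preserves both planes. It is non-trivial on each of them, because $N$ has rank two. The element $\phi_5^2$ also preserves both planes, and has determinant $1$ on each. By proposition \ref{at5}, its eigenvalues on one of them are $\alpha(\phi_5)^2$ and $\alpha(\phi_5)^2/25$. Hence $-7+24i=25$. This is impossible, since $-32+24i$ has norm $1600$.

\subsubsection{Two Lagrangian planes}

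In case 4) there is a quadratic field $K$, unramified outside $30p$, such that the elements outside $G_K$ exchange the two planes. The eigenvalues of such an element are stable under change of sign, and in particular its trace is zero.

The field $K$ is unramified at $p$. Otherwise two of the characters in lemma \ref{atp}, written at a common level $n$, would have exponents differing by $(p^n-1)/2$ modulo $p^n-1$. But their difference has absolute value at most $2(p^n-1)/(p-1)$.

Every Frobenius lift at $5$ has trace $\frac65(\alpha(\phi_5)+\beta(\phi_5))$, where $\alpha(\phi_5)+\beta(\phi_5)$ is $\pm2$ or $\pm4$. This is non-zero, so $5$ splits in $K$. Therefore $K$ is $\Q(i)$, $\Q(\sqrt6)$ or $\Q(\sqrt{-6})$.

A Frobenius lift at $3$ which fixes $\sqrt3$ moves both $i$ and $\sqrt6$, and it has trace $\pm4\sqrt2/3$ by proposition \ref{at3}. This excludes the first two fields. The prime $19$ is inert in the third, which is therefore excluded by lemma \ref{at19}.

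\subsection{Exceptional cases}

The element $1+N$ has order $p$, so case 6) does not occur. It has two Jordan blocks, while a non-trivial unipotent element in the symmetric cube has only one. So case 5) does not occur either.

\subsection{Conclusion}

All the cases of proposition \ref{class} have been excluded. We have proved:

\begin{teo}\label{rigid}
For every prime $p\equiv\pm1\pmod{16}$, the reduction of $\sigma_p$ has image $\Sp(4,p)$. In particular, this group is the Galois group of an extension of $\Q$ unramified outside $30p$.
\end{teo}

\section{The remaining primes}

Put $n=4$ if $p\equiv\pm3\pmod8$, and $n=8$ if $p\equiv\pm7\pmod{16}$. In both cases $\zeta_n+\zeta_n^{-1}$ lies in $\F_p$, and
$$\theta=2+\zeta_n+\zeta_n^{-1}$$
is not a square in $\F_p$. Let $p^*=(-1)^{(p-1)/2}p$. The notation of this section is independent of the previous ones.

\subsection{A family with large monodromy}

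Let $E'/\Q$ be an elliptic curve with a rational point $P$ of order $n$, such that all the $2$-torsion of $E=E'/\langle P\rangle$ is rational. The map $E'\to E/\pm1=\PP^1$ is a Galois cover over $\Q$, with dihedral group of order $2n$ and four branch points. The standard orthogonal representation of this group defines a local system $\Lambda$ of rank two over $\bar\F_p$. It has an $\F_p$-structure, and its four local monodromies are reflections.

Let $X\subset\mathbb A^3$ be the space of binary quadratic forms $Q$ whose roots are distinct and are not branch points. Let $\mathcal L_Q$ be the sign sheaf of the cover $y^2=Q$, with $y$ in $\mathcal O(1)$. The groups $H^1(\PP^1,j_*(\Lambda\otimes\mathcal L_Q))$ form a local system $\mathcal V$ on $X$ of rank $4+2\cdot2-4=4$. It has an $\F_p$-structure and a perfect alternating pairing with values in $\bar\F_p(-1)$.

\begin{lema}\label{mono}
The geometric monodromy group of $\mathcal V$ is $\Sp(4,p)$.
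\end{lema}
\pf Take standard generators $g_0,g_1,\dots,g_4$ of the fundamental group of the six-punctured line, where $g_0$ goes around one root of $Q$ and the others go around the branch points. Then $g_0$ acts by $-1$, and $g_j$ acts by the reflection in a vector $e_j$ with $\langle e_j,e_j\rangle=2$. Each parabolic class contains a unique cocycle $c$ with $c(g_0)=0$. Writing $c(g_j)=x_je_j$ gives coordinates $x_1,\dots,x_4$ on the fibre of $\mathcal V$ (cf. [D-W]).

Move that root twice around the first branch point. This conjugates $g_0$ and $g_1$ by $(g_0g_1)^2$. The latter element acts trivially, and $c((g_0g_1)^2)=-2x_1e_1$. After renormalizing the cocycle, $x_1$ is unchanged and $x_j$ becomes $x_j+2\langle e_1,e_j\rangle x_1$ for $j>1$. For the $l$-th branch point, first conjugate $g_1,\dots,g_{l-1}$ by $g_0$. The same computation then gives
$$x\longmapsto x+x_lw_l,\qquad w_l=\big(2\,{\rm sgn}(j-l)\langle e_l,e_j\rangle\big)_j.$$
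These maps lie in the monodromy group up to sign. As they have odd order, they lie in it.

Join $j$ and $l$ when $\langle e_j,e_l\rangle\neq0$. This graph is connected, because the four reflections generate a non-abelian group. So each $w_l$ is non-zero, and it spans the symplectic orthogonal of the hyperplane $x_l=0$. Hence the $w_l$ form a basis. A non-zero invariant subspace contains some $w_l$, and by connectedness it contains all of them. By McLaughlin's theorem [Mc], an irreducible subgroup of $\Sp(4,p)$ generated by transvections is the whole group when $p$ is odd.\qed

\subsection{Twisting the family}

Choose $\tilde T_1\in E'(\bar\Q)$ with $2\tilde T_1=P$, and $\tilde T_2\in E'[2]$ outside $\langle P\rangle$. Their images $T_1,T_2$ form a basis of $E[2]$. Galois moves $\tilde T_j$ only by a multiple of $(n/2)P$, so $\Q(\tilde T_j)=\Q(\sqrt{c_j})$ for some $c_j\in\Q^*$.

The group $E[2]$ acts on $\PP^1$ by translation. The $T_j$ are represented by anticommuting rational matrices $M_j$ with $M_j^2=d_j$. If $E$ is $y^2=f(x)$ with $f$ monic, we can take $d_j=f'(x(T_j))$. The lifts $\pm M_j/\sqrt{-d_j}\in\SL(2,\bar\Q)$ act on $X$ and on the family $\mathcal L_Q$. The matrix $-1$ acts trivially on $X$ and by $-1$ on $\mathcal L_Q$.

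The group $E[2]$ also acts on $\Lambda$ by isometries. View sections of $\Lambda$ as equivariant functions $F$ on $E'$, and put
$$(f_1F)(e)=R^{-1}F(e+\tilde T_1),\qquad(f_2F)(e)=F(e+\tilde T_2),$$
where $R$ is a rotation whose square is the image of $P$. The $f_j$ are commuting involutions, and Galois multiplies $f_j$ by the character of $\sqrt{c_j}$. The map $f_2$ preserves the $\F_p$-structure. So does $\sqrt\theta\,f_1$, because $1+R^2=\pm\sqrt\theta\,R$.

Let $a,b\in\Q^*$, and let $G_\Q\to E[2]$ be the homomorphism whose $T_1$- and $T_2$-components are the characters of $\sqrt a$ and $\sqrt b$. We twist the Galois action on $(X,\mathcal V)$ by it. The twist $X'$ of $X$ is again open in $\mathbb A^3$, by Hilbert's Theorem 90. On $\mathcal V$ we get an action up to sign. Its obstruction is the sum of the class $(d_1b,d_2a)$ of the twisted conic and the class $(a,c_1)+(b,c_2)$ coming from $\Lambda$. Put $u=d_1c_1$ and $v=d_2c_2$. Since $(d_1,d_2)=0$, the obstruction equals
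$$(av,bu)+(u,v).$$

Now multiply the action of each $g$ by a square root of $\chi(g)$ in $\bar\F_p$. This makes the pairing invariant. It adds to the obstruction a class $\beta_p$, which is trivial at every finite prime other than $p$ and non-trivial at $\infty$. So $\beta_p$ is ramified exactly at $p$ and $\infty$.

Take $a=p^*$. Then $f_1$ occurs exactly when $\chi(g)$ is a non-square, so the resulting operators preserve the $\F_p$-structure. If the total obstruction vanishes, $\mathcal V$ therefore descends to a homomorphism $\pi_1(X')\to\Sp(4,p)$. By lemma \ref{mono}, it is surjective on the geometric fundamental group. We are free to choose $b$, and the classes $(p^*v,bu)$ are all the classes split by $\Q(\sqrt{p^*v})$. Restricting to a general line in $X'$, we conclude:

\begin{prop}\label{crit}
If $\Q(\sqrt{p^*v})$ splits $\beta_p+(u,v)$, then $\Sp(4,p)$ is the Galois group of a regular extension of $\Q(t)$.
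\end{prop}

\subsection{Explicit computations}

We use the standard formulas for $2$-isogenies. The quotient of the curve $y^2=x(x+\alpha^2)(x+\beta^2)$ by $(0,0)$ is
$$y'^2=x'\big(x'-(\alpha+\beta)^2\big)\big(x'-(\alpha-\beta)^2\big),\qquad x'=y^2/x^2.$$
The points with $x=\alpha\beta$ are rational halves of $(0,0)$, and they map to the point with $x'=(\alpha+\beta)^2$. At that point the derivative of the cubic is $\alpha\beta$ modulo squares, and at $x'=0$ it is a square. For any isogeny of the form $x'=y^2/x^2$, the preimages of a rational point with $x'\neq0$ are defined over $\Q(\sqrt{x'})$. All equalities below for $c_j,d_j,u,v$ are modulo squares.

Let $E'$ be $y^2=x(x^2+(\tau^2-2)x+1)$. It has the point $(1,\tau)$ of order $4$, and $c_2=\tau^2-4$. Its quotient by $(0,0)$ is
$$E_1:\ y^2=x(x+\tau^2)(x+4),$$
after the substitution $x'=x+\tau^2$, and $(1,\tau)$ maps to $(0,0)$. In both cases below, $T_2$ is the point $x'=0$ of $E$, so $d_2=1$.

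\medskip\noindent{\it The case $n=4$.} Take $(\alpha,\beta)=(\tau,2)$. Then $d_1=2\tau$ and $c_1=\tau^2+2\tau$, so
$$u=2(\tau+2),\qquad v=\tau^2-4.$$
If $p\equiv3\pmod4$, take $\tau=5/2$, which gives $u=v=1$. If $p\equiv1\pmod4$, take $\tau=14/9$, which gives $u=1$ and $v=-2$. In both cases $(u,v)=0$, and $\Q(\sqrt{p^*v})$ is imaginary and ramified at $p$. So it splits $\beta_p$.

\medskip\noindent{\it The case $n=8$.} Take $\tau=2r^2$, where $r^2+1=s^2$. Then $\tau^2+2\tau$ is a square, so the point $\tilde T_1$ of the previous case is a rational point $P$ of order $8$. With the image of $P$ moved to the origin, the previous curve $E$ has $(\alpha,\beta)=(2s^2,4r)$. Hence $d_1=2r$.

Before that shift, the point $x=\alpha\beta$ has abscissa $x'=4s^2(r+1)^2$. One of its preimages on $E_1$ has $x=4r\big(r^2+r+1+s(r+1)\big)$, and for this point $x+\tau^2=4rs(r+1)(s+1)$. This is $c_1$, and so
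$$u=2s(r+1)(s+1),\qquad v=r^2-1.$$
If $p\equiv3\pmod4$, take $(r,s)=(15/8,17/8)$, which gives $u=17\cdot23$ and $v=7\cdot23$. If $p\equiv1\pmod4$, take $(r,s)=(8/15,17/15)$, which gives $u=15\cdot17\cdot23$ and $v=-7\cdot23$. In both cases $(u,v)$ is ramified exactly at $7$ and $23$. The field $\Q(\sqrt{p^*v})$ is imaginary, and it is ramified at every finite prime where $\beta_p+(u,v)$ is ramified. This remains true for $p=7$ and $p=23$. So it splits that class.

\medskip
Proposition \ref{crit} now gives:

\begin{teo}\label{reg}
For every odd prime $p\not\equiv\pm1\pmod{16}$, the group $\Sp(4,p)$ is the Galois group of a regular extension of $\Q(t)$.
\end{teo}

Combining theorems \ref{rigid} and \ref{reg} with Hilbert's irreducibility theorem and the isomorphism $\Sp(4,2)\cong S_6$, we obtain the main result.

\begin{cor}\label{main}
For every prime $p$, the group $\Sp(4,p)$ is a Galois group over $\Q$.
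\end{cor}

\end{document}
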